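\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Rainbow Hamilton decompositions of edge-colored\\ Dirac graphs and robust expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Hamilton decomposition of an edge-colored graph is called rainbow if none of its cycles repeats a color. We prove that for large $n$, every strongly edge-colored regular graph on $n$ vertices of even degree $D\geq\frac n2$ has a rainbow Hamilton decomposition. The same holds for proper colorings that use each color at most $(\frac14-\eps)D$ times, apart from an explicit family with $D=\frac n2$, and the constant $\frac14$ is best possible. For regular robust expanders and outexpanders of linear degree, including all regular tournaments, it suffices that the coloring is proper and uses each color at most $(1-\eps)k$ times, where $k$ is the number of cycles required. These results are rainbow versions of the Hamilton decomposition theorems of K\"uhn and Osthus and of Csaba, K\"uhn, Lo, Osthus and Treglown. The proofs use neither those theorems nor the regularity lemma.
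\end{abstract}

\section{Introduction}

Our graphs and digraphs are finite and have no loops or parallel edges. An edge-colored graph or digraph is \textit{properly edge-colored} if edges with a common vertex have different colors, \textit{$m$-bounded} if no color is used more than $m$ times, and \textit{rainbow} if it is $1$-bounded. A graph is \textit{strongly edge-colored} if the edges of each color form an induced matching. A \textit{rainbow Hamilton decomposition} is a partition of the edge set into rainbow Hamilton cycles. Paths and cycles in digraphs are directed.

Much is known about the existence of one rainbow Hamilton cycle. Albert, Frieze and Reed \cite{AFR} found one in every $\mu n$-bounded $K_n$, for a small constant $\mu$, and Coulson and Perarnau \cite{CP} extended this to all large graphs of minimum degree at least $\frac n2$. Building on the latter work, Ding, Hu and Jiang settled a conjecture of Cheng, Sun, Tan and Wang \cite{CSTW} for large $n$.

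\begin{theorem}[Ding, Hu and Jiang, \cite{DHJ}]\label{DHJ}
For large $n$, every strongly edge-colored $n$-vertex graph of minimum degree at least $\frac{n+1}{2}$ has a rainbow Hamilton cycle.
\end{theorem}

Without colors, a regular graph of such a degree has far more than one Hamilton cycle. K\"uhn and Osthus \cite{KO} decomposed regular robust outexpanders of linear degree into Hamilton cycles, which proved Kelly's conjecture for large tournaments. This led to the solution of a conjecture of Nash-Williams for large graphs.

\begin{theorem}[Csaba, K\"uhn, Lo, Osthus and Treglown, \cite{CKLOT}]\label{CKLOT}
For large $n$, every $D$-regular $n$-vertex graph with $D\geq\lfloor\frac n2\rfloor$ decomposes into Hamilton cycles and at most one perfect matching.
\end{theorem}

The closest rainbow results are approximate. Kim, K\"uhn, Kupavskii and Osthus \cite{KKKO} and Montgomery, Pokrovskiy and Sudakov \cite{MPS} showed that a properly edge-colored $(1-o(1))\frac n2$-bounded $K_n$ contains $(1-o(1))\frac n2$ edge-disjoint rainbow Hamilton cycles; the paper \cite{KKKO} also treats quasirandom graphs and locally bounded colorings. Exact rainbow decompositions are known for some other spanning structures in complete hosts, such as perfect matchings of $K_{n,n}$ when $n$ is a power of two \cite{AST} and spanning trees of $K_n$ \cite{GKMO}.

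In this paper we obtain exact decompositions into rainbow Hamilton cycles, down to Dirac's degree. For regular graphs of even degree, the single cycle in Theorem~\ref{DHJ} becomes a decomposition.

\begin{theorem}\label{strong}
There exists $n_0$ such that if $n\geq n_0$ and $D\geq\frac n2$ is even, then every strongly edge-colored $D$-regular $n$-vertex graph has a rainbow Hamilton decomposition.
\end{theorem}

Two disjoint cliques show that $\frac n2$ cannot be replaced by $\frac n2-1$. For proper colorings there are exceptions, and we determine them.

\begin{theorem}\label{proper}
For every $\eps>0$ there exists $n_0$ with the following property. Let $n\geq n_0$, let $D\geq\frac n2$ be even, and let $G$ be a properly edge-colored $(\frac14-\eps)D$-bounded $D$-regular $n$-vertex graph. Then exactly one of the following holds:
\begin{itemize}[leftmargin=2em]
\item $G$ has a rainbow Hamilton decomposition;
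\item $D=\frac n2$, and there is a partition $V(G)=V_1\cup V_2$ with $|V_1|=|V_2|$ such that more than half of the edges of $G[V_1]\cup G[V_2]$ have the same color.
\end{itemize}
\end{theorem}

To see that the second case occurs, take $K_{n/2,n/2}$ and \textit{switch} two edges $a_1b_1,a_2b_2$, that is, replace them by the edges $a_1a_2,b_1b_2$ inside the classes. Give the new edges one color and all other edges private colors.

The constant $\frac14$ cannot be increased. Take $K_{2k,2k-1}$, add a perfect matching in the larger class, and switch two edges. This graph is $2k$-regular with $2k=\frac{n+1}2$. Color the $k+2$ edges inside the classes properly with two colors, each used at most $\frac k2+2$ times, and give the other edges private colors. A Hamilton cycle through the edge in the smaller class has two edges in the larger class, so it is not rainbow.

A decomposition into $k$ rainbow cycles can exist only if the coloring is $k$-bounded. For expanders this condition is asymptotically sufficient. An $n$-vertex digraph is a \textit{robust $(\nu,\tau)$-outexpander} if, for each vertex set $X$ with $\tau n\leq|X|\leq(1-\tau)n$, at least $|X|+\nu n$ vertices have at least $\nu n$ in-neighbors in $X$. \textit{Robust $(\nu,\tau)$-expanders} are the graphs defined in the same way using neighbors.

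\begin{theorem}\label{robust}
Let $\eps>0$ and $0<\nu\leq\tau\leq\alpha/8$. Let $n$ be sufficiently large and $k\geq\alpha n$. Suppose that $G$ has $n$ vertices and is either a $k$-regular robust $(\nu,\tau)$-outexpander or a $2k$-regular robust $(\nu,\tau)$-expander. If $G$ is properly edge-colored and $(1-\eps)k$-bounded, then $G$ has a rainbow Hamilton decomposition.
\end{theorem}

Large regular tournaments and graphs of minimum degree at least $(\frac12+\eps)n$ expand robustly for every small $\tau$ and a suitable $\nu$ \cite[Section 13]{KO}. In particular, we get a rainbow version of Kelly's conjecture.

\begin{cor}
Let $\eps>0$ and let $n$ be sufficiently large. Let $G$ be a $k$-regular tournament on $n$ vertices, or a $2k$-regular $n$-vertex graph with $2k\geq(\frac12+\eps)n$. Then every proper $(1-\eps)k$-bounded coloring of $G$ admits a rainbow Hamilton decomposition.
\end{cor}

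Ding, Hu and Jiang \cite{DHJ} also found a rainbow perfect matching in every large strongly edge-colored graph of even order $n$ and minimum degree at least $\frac n2$. This too has a decomposition version.

\begin{cor}\label{PM}
For large even $n$ and any $D>\frac n2$, every strongly edge-colored $D$-regular $n$-vertex graph $G$ decomposes into rainbow perfect matchings.
\end{cor}

\begin{proof}[Proof of Corollary \ref{PM}]
If $D$ is even, split each cycle given by Theorem~\ref{strong} into two matchings. If $D$ is odd, then $D-1\geq\frac n2$. Deleting any perfect matching and applying Theorem~\ref{strong}, we find a rainbow perfect matching $M$. Now apply the theorem to $G-M$.
\end{proof}

The three theorems rest on one extension lemma (Lemma~\ref{ext}), whose proof borrows several ideas. The plan of absorbing every possible leftover of a sparse reserve, by means of fake edges and small private absorbers, is the refined absorption method of Delcourt and Postle \cite{DP}; see also \cite{LP} for Latin squares. Matching templates go back to Montgomery \cite{M}, and regularizing before the nibble is in the spirit of \cite{GKLO}. Exchanges between cycle factors were used in \cite{KO}, and our chains of exchanges are modeled on the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy \cite{BMMP}. The main new ingredients are an absorber that needs only short paths in the host graph, and an exchange that merges two cycles of one factor without affecting the cycle structure of any other factor.

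\medskip
\noindent\textbf{Notations.} We write $c(e)$ for the color of an edge $e$, and $e_G(X)$ and $e_G(X,Y)$ for the numbers of edges inside $X$ and from $X$ to $Y$. A \textit{linear forest} is a possibly empty union of vertex-disjoint nontrivial paths; vertices outside it have degree $0$ in it. A digraph is \textit{Eulerian} if every vertex has equal in- and out-degree. Constants in a hierarchy $a\ll b$ are chosen from right to left. The elements of $[k]=\{1,\dots,k\}$, which index the cycles, are called \textit{labels}.

\section{Preliminaries}

\subsection{Cut-dense graphs}

A graph $H$ is \textit{$\nu$-cut-dense} if $e_H(S,\overline S)\geq\nu|S||\overline S|$ for every $S\subseteq V(H)$. For example, $K_{m,m}$ is $\frac12$-cut-dense. Looking at the smaller side of a cut gives the following.
\begin{itemize}
\item[$(*)$] If we delete at most $\theta N$ vertices from a $\nu$-cut-dense $N$-vertex graph, and at most $\theta N$ edges at each remaining vertex, then the result is $(\nu-4\theta)$-cut-dense.
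\end{itemize}
The \textit{double cover} of a digraph has two copies $v^+,v^-$ of each vertex $v$, and an edge $x^+y^-$ for each edge $xy$. For a graph, each edge is taken in both directions.

\begin{lemma}\label{flow}
Let $H$ be a $\nu$-cut-dense $N$-vertex graph, and let $b:V(H)\to[-\rho,\rho]$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $H$ is bipartite and $b$ has the same sum on both classes, then there is $g:E(H)\to\mathbb R$ with $|g|\leq 2\rho/(\nu N)$ and $\sum_{e\ni v}g(e)=b(v)$ for all $v$.
\item If $\rho\leq\nu N/2$ and $b$ is integral with sum $0$ and $b(v)\equiv d_H(v)\pmod 2$ for all $v$, then $H$ has an orientation with $d^+(v)-d^-(v)=b(v)$ for all $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), first negate $b$ on one class. In both cases we then have $|b(S)|\leq\rho\min\{|S|,|\overline S|\}\leq\frac{2\rho}{\nu N}e_H(S,\overline S)$ for all $S$. By the max-flow min-cut theorem, there is a flow with net outflow $b$ and value at most $2\rho/(\nu N)$ on each edge. This proves (i). In (ii), the flow defines a fractional orientation with the integer out-degrees $(d_H(v)+b(v))/2$, and flow integrality gives an orientation with these out-degrees.
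\end{proof}

We call an $n$-vertex graph $G$ \textit{$\gamma$-close to $2K_{n/2}$} if it has a partition $V_1\cup V_2$ with $|V_1|,|V_2|\geq n/3$ and $e_G(V_1,V_2)\leq\gamma n^2$. It is \textit{$\gamma$-close to $K_{n/2,n/2}$} if instead $e_G(V_1)+e_G(V_2)\leq\gamma n^2$. For regular graphs, the classification used in \cite{CP,DHJ} gives the following.

\begin{lemma}[Lemma 1.3.2, \cite{CKLOT}]\label{class}
Suppose $1/n\ll\nu\ll\tau,\gamma<1$. Every regular $n$-vertex graph of degree at least $n/2$ is $\gamma$-close to $2K_{n/2}$, or $\gamma$-close to $K_{n/2,n/2}$, or a robust $(\nu,\tau)$-expander.
\end{lemma}

\subsection{Extending rainbow linear forests}

Let $P_1,\dots,P_k$ be edge-disjoint rainbow linear forests in a $k$-regular digraph or a $2k$-regular graph $G$. Form $G'$ by deleting their edges from $G$ and then deleting isolated vertices, and put $W=V(G')$. Every vertex outside $W$ is an inner vertex of a path in each $P_i$. The following key lemma is proved in Section~\ref{sec:ext}.

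\begin{lemma}\label{ext}
Suppose $1/n\ll\beta\ll\alpha,\nu,\eps<1$ and $k\geq\alpha n$. Let $G$ be a properly edge-colored $k$-regular $n$-vertex digraph, with $P_i,G',W$ as above. Let $W_1,\dots,W_t$ partition $W$, where $t\in\{1,2\}$, and let $\sigma$ be a permutation of $[t]$. Suppose that
\begin{enumerate}[label=\rm(\textbf{A\arabic*})]
\item\label{A1} each $P_i$ has at most $\beta n$ edges, and each vertex and each color of $G'$ occurs in at most $\beta n$ of the $P_i$;
\item\label{A2} $G'$ is $(1-\eps)k$-bounded;
\item\label{A3} the double cover of $G'$ is the union of $\nu$-cut-dense graphs $B_a$, $a\in[t]$, where $B_a$ has classes $W_a^+$ and $W_{\sigma(a)}^-$;
\item\label{A4} for all $i$ and $a$, the number of vertices of $W_a$ with out-degree $0$ in $P_i$ equals the number of vertices of $W_{\sigma(a)}$ with in-degree $0$ in $P_i$;
\item\label{A5} if $t=2$ and $\sigma$ is the identity, then each $P_i$ has a component with one end in $W_1$ and the other in $W_2$.
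\end{enumerate}
Then $G$ has a rainbow Hamilton decomposition whose $i$th cycle contains $P_i$.
\end{lemma}

\begin{cor}\label{und}
Suppose $1/n\ll\beta\ll\alpha,\nu,\eps<1$ and $k\geq\alpha n$. Let $G$ be a properly edge-colored $2k$-regular $n$-vertex graph, with $P_i,G',W$ as above. Suppose that \ref{A1}, \ref{A2} and one of the following hold.
\begin{enumerate}[label=\rm(\textbf{B\arabic*})]
\item\label{B1} The double cover of $G'$ is $\nu$-cut-dense.
\item\label{B2} $G'$ is the disjoint union of $G'[W_1]$ and $G'[W_2]$, both with $\nu$-cut-dense double covers, and each $P_i$ has a positive even number of components with one end in $W_1$ and the other in $W_2$.
\item\label{B3} $G'$ is a $\nu$-cut-dense bipartite graph with classes $W_1,W_2$, and for each $i$ we have $\sum_{v\in W_1}(2-d_{P_i}(v))=\sum_{v\in W_2}(2-d_{P_i}(v))$.
\end{enumerate}
Then $G$ has a rainbow Hamilton decomposition.
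\end{cor}

\begin{proof}
Take $t=1$ in \ref{B1}. Otherwise take $t=2$, with $\sigma$ the identity in \ref{B2} and the transposition in \ref{B3}. Direct the paths of each $P_i$; in \ref{B2}, direct half of the paths between $W_1$ and $W_2$ each way. Then \ref{A4} is clear in the first two cases, and \ref{A5} holds. In the third case, let $p_a$ and $q_a$ count the vertices of $W_a$ with out-degree $0$ and in-degree $0$ in $P_i$. We have $p_1+p_2=q_1+q_2$ and $p_1+q_1=p_2+q_2$, so $p_1=q_2$ and $p_2=q_1$, which is \ref{A4}.

Independently give each edge of $G'$ each direction with probability $\frac14$, and leave it unoriented with probability $\frac12$. Each component $U$ of $G'$ is $\nu$-cut-dense. For a cut whose smaller side has size $j$, Chernoff's bound has error probability $e^{-\Omega(jn)}$, and there are at most $(2n)^j$ such cuts. So we may assume that the oriented edges already make each $B_a$ $(\nu/8)$-cut-dense, and that the unoriented edges on each $U$ form a $(\nu/4)$-cut-dense graph. We may also assume that the in- and out-degree of each vertex, including the forests, differ by at most $2\beta n$. These differences sum to zero on $U$, and they have the parities of the unoriented degrees. Lemma~\ref{flow}(ii) completes the orientation to a $k$-regular digraph, to which Lemma~\ref{ext} applies.
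\end{proof}

\section{Proofs of Theorems \ref{strong}, \ref{proper} and \ref{robust}}

We treat the three cases of Lemma~\ref{class} separately and combine them at the end of the section.

\subsection{Robust expanders}

\begin{proof}[Proof of Theorem \ref{robust}]
By Lemma~\ref{ext} and Corollary~\ref{und} with all $P_i$ empty, it is enough to show that the double cover of $G$ is $(\nu^2/2)$-cut-dense. It is $d$-regular for some $d\geq\alpha n$. Let $S=X^+\cup Y^-$ with $|S|\leq n$. If $|S|\leq d/2$, then at least $d|S|/2$ edges leave $S$. If $||X|-|Y||\geq\nu n/2$, then at least $d\nu n/2$ edges leave $S$, by regularity. Otherwise $\tau n\leq|X|\leq(1-\tau)n$. So at least $\nu n/2$ vertices outside $Y$ have at least $\nu n$ in-neighbors in $X$, and at least $\nu^2n^2/2$ edges leave $S$. Each of these bounds suffices.
\end{proof}

\subsection{Exceptional edges}\label{sec:exc}

This part sets up both remaining cases. Suppose $1/n\ll\gamma\ll\eps\leq1/100$. Let $G$ be properly edge-colored and $2k$-regular with $2k\geq n/2$, and $\gamma$-close to $2K_{n/2}$ or to $K_{n/2,n/2}$. Let $F$ be the set of edges between $V_1$ and $V_2$ in the first case, and the set of edges inside $V_1$ or $V_2$ in the second. Choose the partition, with both parts of size at least $n/3$, to minimize $|F|$.

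Summing the degrees in each part shows that both parts have at least $2k-6\gamma n$ vertices. Hence $|V_1|$, $|V_2|$ and $2k$ are all within $6\gamma n$ of $n/2$, and $G$ misses only $O(\gamma n^2)$ edges of the two cliques or of the complete bipartite graph. Moving a vertex does not decrease $|F|$, so
\begin{equation}\label{dF}
d_F(v)\leq k\quad\text{for all }v.
\end{equation}

Put $s=\gamma^{1/3}n$; in this section the constants in $O(\cdot)$ are absolute. The \textit{points} of an edge are its two ends and its color. Two edges share at most one point. A point is \textit{exceptional} if it belongs to at least $s$ edges of $F$, and \textit{ordinary} otherwise. There are at most $3\gamma^{2/3}n\leq s$ exceptional points. Let $\cE$ consist of $F$ and all edges with an exceptional point. Then $|\cE|\leq4s^2$. An ordinary point belongs to at most $2s$ edges of $\cE$, and an exceptional point belongs to at most $s$ edges with another exceptional point.

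For an exceptional vertex $v$, consider the edges whose only exceptional point is $v$. Those in $F$ form the \textit{star} of $v$, and the others are called \textit{plain}.

We will give labels to the edges of $\cE$, and $P_i$ will be the set of edges with label $i$. A partial labeling is \textit{valid} if, for each $i$,
\begin{itemize}[leftmargin=2em]
\item $P_i$ is rainbow and has $O(s)$ edges;
\item ordinary vertices have degree at most $1$ in $P_i$, and exceptional vertices at most $2$;
\item the edges of $P_i$ between exceptional vertices form a matching.
\end{itemize}
Then $P_i$ is a linear forest whose paths have at most three edges. In greedy steps we always avoid the at most $4s$ labels that already have more than $s$ edges. The other steps add $O(s)$ edges to each label in total, so the size condition will be automatic. We repeatedly use the consequence of Hall's theorem that a bipartite graph with classes of size $m$ and minimum degree at least $m/2$ has a perfect matching.

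\begin{lemma}\label{plain}
A valid labeling of the non-plain edges of $\cE$ extends to a valid labeling of $\cE$.
\end{lemma}

\begin{proof}
Treat the exceptional vertices $v$ in turn. By \eqref{dF} there are at least $k-s$ plain edges at $v$. They are as many as the free places at $v$, where label $i$ offers $2-d_{P_i}(v)$ places. Each of these edges is barred from at most $4s$ labels by its two ordinary points, and each label bars $O(s)$ of the edges. Apply Hall's theorem.
\end{proof}

For a valid labeling of $\cE$, the set $W$ consists of the ordinary vertices, and $G'$ has minimum degree at least $2k-2s$. Put $W_a=V_a\cap W$. Then \ref{A1} holds with $\beta=O(\gamma^{1/3})$, and by $(*)$ the cut-density condition in \ref{B2} or \ref{B3} holds with $\nu=\frac13$. So only \ref{A2} and the last condition of \ref{B2} or \ref{B3} remain to be checked.

Finally, suppose that $G$ is any strongly edge-colored $2k$-regular graph with $2k\geq n/2$, and that some color has $m$ edges. Exactly $2m(2k-1)$ edges leave the vertex set covered by this color, so $2m(2k-1)\leq2k(n-2m)$. It follows that
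\begin{equation}\label{size}
m\leq k\qquad\text{and}\qquad 2m\leq n/2+1.
\end{equation}

\subsection{Graphs close to $2K_{n/2}$}

\begin{lemma}\label{twoclique}
Let $G$ be as in Section~\ref{sec:exc} and $\gamma$-close to $2K_{n/2}$. If $G$ is strongly edge-colored or $(\frac12-\eps)k$-bounded, then $G$ has a rainbow Hamilton decomposition.
\end{lemma}

\begin{proof}
An induced matching with more than $(\frac12-\eps)k$ edges would give $\Omega(n^2)$ non-edges inside one part. So $G$ is $(\frac12-\eps)k$-bounded in both cases, which gives \ref{A2}.

Let $|V_1|\leq|V_2|$. Every vertex of $V_a$ has $F$-degree at least $2k+1-|V_a|$. Either $|V_1|=|V_2|=2k$ or $|V_1|\leq2k-1$, and in both cases
\begin{equation}\label{many}
|F|\geq2k\qquad\text{and}\qquad\sum_{v\text{ ordinary}}d_F(v)\geq4k-O(s).
\end{equation}
Also $|F|$ is even, because all degrees in $G$ are even.

A \textit{cherry} is a pair of edges in the same star. Remove cherries from each star with more than $(\frac12+\frac\eps4)k$ edges until it has at most that many. We claim that at least $2k$ edges of $F$ remain. This is clear if nothing was removed. Otherwise let $x\geq k/2$ be the number of edges in stars and $y=|F|-x$. By \eqref{many}, $x+2y\geq4k-O(s)$, and by \eqref{dF} at least $(\frac12+\frac\eps5)x+y\geq2k$ edges remain. Continue removing cherries until exactly $2k$ edges remain or each star has at most one edge left. Let $F'$ be the remaining set.

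We next partition $F'$ into pairs of edges with no common point. If $|F'|>2k$, then all vertices have $F'$-degree $O(s)$. Each edge of $F'$ then shares a point with at most $(\frac12-\eps)k+O(s)$ others, and Dirac's theorem gives the pairing. If $|F'|=2k$, then at most $60$ points belong to $k/10$ or more edges of $F'$, so $O(1)$ edges have two such points. Each of these shares a point with at most $3k/2$ edges of $F'$, and we find mates for them greedily. Every other edge shares a point with at most $0.8k$ edges, and Dirac's theorem pairs the rest.

Give $k$ of the pairs distinct labels. Further pairs exist only if $|F'|>2k$. In that case each pair shares a point with at most $(1-2\eps)k+O(s)$ edges of $F'$, so we can label them greedily. Now every label has a nonempty rainbow matching of even size.

Next label greedily the non-plain edges $e$ of $\cE\setminus F$. Avoid the labels in which $c(e)$ or an ordinary end of $e$ occurs. Avoid also those in which an exceptional end of $e$ lies on an edge with two or more exceptional points. If both ends of $e$ are exceptional, fix one of them and avoid the labels in which it lies on an edge of $F'$. At most $(\frac12-\eps)k+(\frac12+\frac\eps4)k+O(s)<k$ labels are excluded.

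Then give each removed cherry a label in which none of its points occurs. If its center $v$ has $r$ star edges in $F'$, then $v$ occurs in at most $r+s+(k-r)/2\leq0.8k$ labels. The other points of the cherry are ordinary, so a suitable label exists. Finish by Lemma~\ref{plain}.

By construction, a component of $P_i$ meets $F$ in one edge of $F'$, or in one cherry, or not at all. It has ends in both $W_1$ and $W_2$ exactly in the first case. Thus \ref{B2} holds, and Corollary~\ref{und} applies.
\end{proof}

\subsection{Graphs close to $K_{n/2,n/2}$}

Call a partition of $V(G)$ into two equal parts \textit{dominated} if more than half of the edges inside the parts have the same color.

\begin{lemma}\label{bip}
Let $G$ be as in Section~\ref{sec:exc} and $\gamma$-close to $K_{n/2,n/2}$. Suppose that $G$ is strongly edge-colored (the strong case), or that $G$ is $(\frac12-\eps)k$-bounded and has no dominated partition (the bounded case). Then $G$ has a rainbow Hamilton decomposition.
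\end{lemma}

\begin{proof}
Let $\delta=|V_1|-|V_2|\geq0$. Edges inside $V_1$ are \textit{positive} and edges inside $V_2$ are \textit{negative}. By regularity, $e_G(V_1)-e_G(V_2)=\delta k$. The \textit{sum} of a label is its number of positive edges minus its number of negative edges. For a valid labeling of $\cE$ we have
\[
\sum_{v\in W_a}(2-d_{P_i}(v))=2|V_a|-2e_{P_i}(V_a)-e_{P_i}(V_1,V_2),
\]
so \ref{B3} holds if every label has sum $\delta$.

\step{Step 1. Large colors.}
In the strong case, call a color \textit{large} if it has at least $\eps k$ edges, and \textit{huge} if it has more than $0.9k$. In the bounded case no color is called large or huge.

Let $S$ be the vertex set covered by a large color with $m$ edges. It induces a matching, and there are only $O(\gamma n^2)$ non-edges between the parts. So one part, the \textit{home} of the color, contains all but at most $s$ vertices of $S$. In particular large colors are exceptional, and \ref{A2} holds in both cases. A vertex $v\in S$ outside the home has only one neighbor in $S$, so
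\begin{equation}\label{stray}
d_F(v)\geq2m-O(s).
\end{equation}
By \eqref{dF}, a huge color therefore lies entirely inside its home. It leaves fewer than $0.3k$ vertices of its home uncovered, and every edge of another color inside the home meets one of these. So each part is the home of at most one huge color.

An edge of $F$ is \textit{stray} if its color is large and it lies outside the home of that color. Allot each stray edge to one of its ends. We now form disjoint \textit{groups} of edges of $F$. The group of a large color consists of its edges inside its home. Each vertex $v$ with $d_F(v)\geq\eps k/10$ also has a group, consisting of its star and the stray edges allotted to it. By \eqref{stray}, every stray edge is in a group. All edges in a group have the same sign, and there are at most $k$ of them by \eqref{dF} and \eqref{size}. The remaining edges of $F$ are \textit{loose}; their colors are not large.

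\step{Step 2. Pairing loose edges.}
A \textit{domino} consists of a positive edge and a negative edge with different colors. Take a largest family of disjoint dominoes of loose edges, and call the unused loose edges \textit{single}. We arrange that all single edges have the same sign.

Suppose both signs occur. By maximality all single edges have the same color $c$. Moreover, every domino contains color $c$, since otherwise it could be combined with two single edges to form two dominoes. Let $b$ be the number of negative single edges and $b_c\geq b$ the total number of negative edges of color $c$. Then at most $b_c-b$ loose positive edges have a color other than $c$. We choose $b$ positive edges from the groups, called \textit{partners}, whose colors are neither $c$ nor huge.

In the bounded case, at most $e_G(V_1)$ edges of $F$ have color $c$. For $\delta\geq1$ this follows from $e_G(V_1)\geq k$, and for $\delta=0$ it holds because the partition is not dominated. Hence at least $b_c$ positive edges avoid $c$, and at least $b$ of them lie in groups. Take any $b$ of these as partners. They are star edges, so their colors are ordinary.

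In the strong case, take a positive edge $xy$ of color $c$. Both $x$ and $y$ have at least $2b_c$ non-neighbors in $V_2$, and $|V_2|\leq2k$, so $d_F(x),d_F(y)\geq2b_c$. The edges at $x$ or $y$ have distinct colors. Among the positive ones other than $xy$, at most $b_c-b+1$ are loose or have a huge color. Discard these. At least one edge remains, and if $b\geq2$ then at least $b_c+b-2\geq b$ remain at each of $x$ and $y$. Choose $b$ partners, at most $\lceil b/2\rceil$ at each of $x$ and $y$. The group of any vertex $v$ contains at most $d_F(v)/4+2$ partners, and the group of a color contains at most two.

Remove the partners from their groups, and pair them with the negative single edges to form $b$ \textit{extra dominoes}. If a group now has fewer than $\eps k/20$ edges, dissolve it and regard its edges as loose and single. This can happen only in the bounded case, and only to positive groups. All single edges now have the same sign.

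\step{Step 3. Labeling.}
Two non-plain edges of $\cE$ \textit{conflict} if they share a point, unless that point is a vertex $v$ and exactly one of the two is a star edge in the group of $v$. We give conflicting edges different labels, which ensures validity. Call an edge of $\cE$ at a vertex $v$ \textit{outer} if it is not plain, not a partner, and not a star edge in the group of $v$. There are at most $\eps k/10+2s$ outer edges at each vertex.

A loose edge conflicts with at most $(\frac12-\eps)k+\eps k/5+O(s)\leq(1-\eps)k/2$ loose edges. The Hajnal--Szemer\'edi theorem \cite{HS} says that a graph of maximum degree less than $k$ has a proper vertex $k$-coloring whose classes differ in size by at most one. Use it to label the single edges. Then give each domino of the original family a label greedily. The sums of the labels now differ by at most one.

Next, each group in turn books as many distinct labels as it has edges. A positive group books labels with the smallest current sums, and a negative group books labels with the largest. Each booking counts as an edge of the group's sign. The sums continue to differ by at most one. At the end their total is $\delta k$, so they all equal $\delta$. We assign the edges of each group bijectively to its booked labels, in the following order.
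\begin{itemize}[leftmargin=2em]
\item \textit{Groups of colors.} Such a group has at least $\eps k-O(s)$ edges. Each edge is barred from at most $\eps k/5+O(s)$ labels, and each label bars $O(s)$ edges. Apply Hall's theorem.
\item \textit{Stray edges.} Suppose the color of a stray edge has $m\geq\eps k$ edges. By \eqref{stray} and Step 2, the group containing this edge has at least $3m/2-O(s)$ unused booked labels. At most $m+\eps k/5+O(s)$ labels are barred, so we may proceed greedily.
\item \textit{Star edges in groups.} Each group of a vertex has at least $\eps k/20-s$ edges left. Each of them is barred from $O(s)$ labels, and each label bars $O(s)$ of them. Apply Hall's theorem.
\end{itemize}

The non-plain edges of $\cE\setminus F$ do not have huge colors. Each is barred from at most $0.9k+\eps k/5+O(s)$ labels, so we label them greedily.

Finally, we label the extra dominoes greedily. For each one, avoid the labels containing either of its colors; these include the labels of all earlier extra dominoes. There are at most $(\frac12-\eps)k+2s$ such labels in the bounded case, and at most $(\eps+0.9)k$ in the strong case. Outer edges at the four ends exclude at most $2\eps k/5+O(s)$ further labels, so a label is available. All sums are still $\delta$. Lemma~\ref{plain} and Corollary~\ref{und} complete the proof.
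\end{proof}

\subsection{Combining the cases}

\begin{proof}[Proof of Theorem \ref{proper}]
Write $D=2k$ and assume $\eps\leq1/100$. If there is no dominated partition, then Lemmas~\ref{class}, \ref{twoclique} and~\ref{bip} and Theorem~\ref{robust}, with $\alpha=1/4$ and $\tau=1/32$, give a rainbow Hamilton decomposition.

Suppose a partition is dominated by a color $c$. Fewer than $D/2$ edges lie inside its parts, so some vertex has no neighbor in its own part. Hence $D=n/2$. Every Hamilton cycle has equally many edges inside the two parts. In a rainbow Hamilton decomposition, each inside edge of color $c$ would thus lie on its own cycle together with an inside edge of another color. This contradicts domination.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strong}]
Write $D=2k$, and fix $\gamma$ such that Lemmas~\ref{twoclique} and~\ref{bip} hold with $\eps=1/100$. We may assume that $G$ is $\gamma$-close to neither extremal graph, so it is a robust $(\nu,1/32)$-expander for a small constant $\nu$. Suppose some color has $m\geq(1-\gamma)k$ edges, covering a set $S$. By \eqref{size}, both $S$ and $\overline S$ have at least $n/3$ vertices, and
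\[
e_G(S)+e_G(\overline S)=kn-2m(2k-1)\leq\gamma kn+n\leq\gamma n^2,
\]
a contradiction. So $G$ is $(1-\gamma)k$-bounded, and Theorem~\ref{robust} applies.
\end{proof}

\section{Proof of Lemma \ref{ext}}\label{sec:ext}

In this section the constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $\alpha$ and $\nu$, and $\eta=\sqrt\beta$. The \textit{regions} of $G'$ are $W_1$ and $W_2$ if $t=2$ and $\sigma$ is the identity. Otherwise the only region is $W$.

\subsection{Triangles, resources and short paths}

For $v\in W$, the pair $(v^+,i)$ is a \textit{slot} if $v$ has out-degree $0$ in $P_i$, and $(v^-,i)$ is a slot if $v$ has in-degree $0$ in $P_i$. For $a\in[t]$, let $T_a$ be the digraph with \textit{nodes} $W_a^+\cup W_{\sigma(a)}^-\cup[k]$ and the following \textit{arcs}:
\begin{itemize}[leftmargin=2em]
\item $x^+\to y^-$ for each edge $x^+y^-$ of $B_a$;
\item $y^-\to i$ for each slot $(y^-,i)$, and $i\to x^+$ for each slot $(x^+,i)$.
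\end{itemize}
We identify arcs with the edges of $G'$ and the slots that they represent. By regularity and \ref{A4}, $T_a$ is Eulerian. Giving label $i$ to an edge $e=xy$ corresponds to the triangle $x^+y^-i$, which we denote by $(e,i)$. Triangle decompositions of the $T_a$ therefore extend the $P_i$ to a decomposition of $G$ into \textit{cycle factors}, that is, spanning unions of disjoint cycles.

From now on, the \textit{points} are the vertices and colors of $G'$ and the labels. The \textit{resources} are the edges of $G'$, the pairs $(v,i)$ of a vertex and a label, and the pairs $(c,i)$ of a color and a label. An edge \textit{involves} its ends and its color, and a pair or slot involves its two points. Resources will be \textit{claimed}, each at most once. Initially we claim $(v,i)$ and $(c,i)$ whenever $v$ or $c$ occurs in $P_i$. The claims are \textit{sparse} if
\begin{itemize}[leftmargin=2em]
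\item each vertex and each color is involved in at most $\eta n$ claimed resources;
\item for each label $i$, at most $\eta n$ pairs $(v,i)$ are claimed, and each vertex lies on at most $\eta n$ edges $e$ for which $(c(e),i)$ is claimed.
\end{itemize}
By \ref{A1}, all these quantities are initially $O(\beta n)$.

\begin{lemma}\label{path}
Let $J$ be $B_a$ for some $a$, or $G'[U]$ for a region $U$. Let $u,v\in V(J)$ correspond to distinct vertices of $G$. Forbid $O(\eta n)$ vertices, and a set of edges with $O(\eta n)$ edges at each vertex. Then $J$ has a rainbow path from $u$ to $v$ of length $O(1)$ that visits no vertex of $G$ twice and has no forbidden edge or forbidden inner vertex.
\end{lemma}

\begin{proof}
Let $N=|V(J)|=\Omega(n)$, and regard the edges of $B_a$ as directed both ways. We claim that $e_J(S,\overline S)\geq\frac\nu2|S||\overline S|$ for all $S$. This is clear for $B_a$. For $G'[U]$, applying \ref{A3} to $S^+\cup S^-$ gives $e_J(S,\overline S)+e_J(\overline S,S)\geq2\nu|S||\overline S|$. All in- and out-degrees in $G'$ lie in $[k-\beta n,k]$, so the two terms differ by at most $\beta n\min\{|S|,|\overline S|\}$. The claim follows. In particular, all in- and out-degrees in $J$ are at least $\nu N/3$.

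Let $N_1$ be the in-neighborhood of $v$. Obtain $N_{j+1}$ from $N_j$ by adding all vertices with at least $\nu^2N/12$ out-neighbors in $N_j$. By the claim, this adds at least a $\nu^2/12$ fraction of $\overline{N_j}$. So $|\overline{N_r}|\leq\nu N/6$ for some $r=O(1)$, and $u$ has at least $\nu N/6$ out-neighbors in $N_r$.

Walk from $u$ into $N_r$, then into sets $N_j$ of smaller and smaller index until $N_1$ is reached, and then to $v$. Each step before the last has $\Omega(n)$ choices. Since the coloring is proper, the requirements exclude only $O(\eta n)$ of them. On entering $N_1$ we also require the edge to $v$ to be permitted and to have a new color, which excludes $O(\eta n)$ more choices.
\end{proof}

\subsection{Gadgets}

We use four kinds of gadgets. Each has some prescribed points, its \textit{roots}. Its other points are \textit{new}, and are required to be distinct from each other and from the roots. In particular, its new edges have distinct colors.

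\step{Paths.}
An \textit{$i$-path} between two given vertices of a region is a rainbow path whose edges get label $i$. It claims its edges $e$, their pairs $(c(e),i)$, and the pairs $(w,i)$ for its inner vertices $w$.

\step{Connectors.}
Let $p,q$ be nodes of $T_a$ that are not copies of one vertex of $G$; they may be the same label. A \textit{connector} is a trail from $p$ to $q$ in $T_a$ with new inner nodes, whose length is $2$, $3$ or $4$, as determined by the classes of $p$ and $q$. It claims its edges, and the pair $(v,i)$ for each of its slots $(v^\pm,i)$.

\step{Absorbers.}
A \textit{cell} is a closed trail $C=i_1x_1^+y_1^-i_2\cdots i_rx_r^+y_r^-i_1$ in $T_a$, of length at most $16$, such that the edges $x_jy_j$ form a rainbow matching in $G$. An \textit{absorber} for $C$ is rooted at the points of $C$. It consists of a new label $\ell$ and paths $Q_j$ in $B_a$ from $x_j^+$ to $y_{j-1}^-$, with indices modulo $r$. Its arc set $A_C$ consists of the edges of the $Q_j$, the slots $(w,\ell)$ for all nodes $w$ of $Q_j$, and the slots $(w,i_j)$ for all inner nodes $w$ of $Q_j$. Each $Q_j$ has odd length, so we have two triangle decompositions.
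\begin{itemize}[leftmargin=2em]
\item Labeling each $Q_j$ alternately $\ell,i_j,\dots,\ell$ decomposes $A_C$.
\item Labeling each $Q_j$ alternately $i_j,\ell,\dots,i_j$, and giving each $x_jy_j$ label $\ell$, decomposes $A_C\cup C$.
\end{itemize}
The absorber claims the edges in $A_C$, the pair $(v,i)$ for each slot $(v^\pm,i)$ in $A_C$, and $(c(e),i)$ for each triangle $(e,i)$ in either decomposition.

\step{Toggles.}
A \textit{toggle} for a label $i=i_1$ in a region has two new labels $i_2,i_3$. It has the six edges from vertices $x,x'$ to vertices $y_1,y_2,y_3$, and the four edges from vertices $z,z'$ to vertices $w_2,w_3$. It claims these ten edges, and the pairs of their ends and colors with each of the three labels. Put $y_4=y_1$. For $r\in\{2,3\}$, the toggle also has $i_r$-paths from $y_r$ to $z$, from $w_r$ to $x'$, and from $y_{r+1}$ to $z'$. Its edges can be labeled in two ways:
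\[
\begin{array}{c|c|c}
 &\text{label }i&\text{label }i_r\ \ (r=2,3)\\ \hline
\text{first state}&xy_1,\ x'y_2& x\,y_r\cdots z\,w_r\cdots x'\,y_{r+1}\cdots z'\,w_{5-r}\\
\text{second state}&xy_2,\ x'y_1& x\,y_{r+1}\cdots z'\,w_r\cdots x'\,y_r\cdots z\,w_{5-r}
\end{array}
\]
Both states use the same edges. For $r=2,3$, label $i_r$ gets one path, with the same ends and vertex set in both states. We call $xy_1$ and $x'y_2$ the \textit{handles}. Suppose that, in a decomposition into cycle factors, the toggle is in its first state and its handles lie on different cycles of the $i$th factor. Then changing the state merges these two cycles and preserves the vertex set of every other cycle in every factor.

\begin{lemma}\label{gadget}
Suppose the claims are sparse and $Z$ is a set of $O(\eta n)$ points. Then each gadget can be built on given roots, with $O(1)$ points, so that its new points avoid $Z$ and it claims only previously unclaimed resources.
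\end{lemma}

\begin{proof}
For a given bounded set of labels, forbid the vertices that are in $Z$ or are claimed with one of these labels. Forbid also the edges that are claimed, or whose color is in $Z$ or is claimed with one of the labels. As we go, add to $Z$ the points already in the gadget. By sparseness and properness, Lemma~\ref{path} applies, and it gives $i$-paths.

For a connector, choose the inner nodes in order. Each has at least $k-\beta n$ candidates, since a copy of a vertex is adjacent along the trail to only one other such copy. Only $O(\eta n)$ candidates are excluded. For an absorber, choose a new label $\ell\notin Z$ that is not claimed with any vertex or color of the cell, and apply Lemma~\ref{path} $r$ times.

For a toggle, choose $i_2,i_3\notin Z$ and delete the forbidden vertices and edges from the region. The minimum out-degree is still at least $k/2$, so some two vertices $x,x'$ have $\Omega(n)$ common out-neighbors. Choose $y_1,y_2,y_3$ among these greedily so that the six edges are rainbow. Find $z,z',w_2,w_3$ in the same way, and then the six paths.
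\end{proof}

Call a family \textit{thin} if each point is involved in at most $n^{1-\kappa}$ of its members, for some absolute constant $\kappa>0$. We build gadgets in a bounded number of \textit{rounds}. In a round with $O(n^{2-\kappa})$ gadgets, we build them one at a time, and put into $Z$ every point that has already been new in $n^{1-\kappa/2}$ of them. Then $|Z|=O(n^{1-\kappa/2})$ throughout. Every gadget has a vertex or a label among its roots. So if the family of root sets is thin, then the resulting family of gadgets is thin. Such a \textit{thin round} adds only $o(n)$ to each quantity in the definition of sparseness.

\subsection{Absorbing a thin leftover}

\begin{lemma}\label{omni}
Let $R$ be a thin set of arcs of $T_a$ whose resources are claimed. In two thin rounds we can build a set $A$ of arcs of $T_a$, disjoint from $R$, such that for every Eulerian $L\subseteq R$ the set $A\cup L$ decomposes into triangles of the absorbers built.
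\end{lemma}

We need two facts. The first concerns the Bene\v{s} network \cite{Benes}; see also \cite[Section 3.2]{Leighton}. For every power of two $m\geq2$, this is an acyclic digraph with $m$ sources, $m$ sinks, $O(m\log m)$ vertices and all in- and out-degrees at most $2$. In it, any $j$ sources can be joined to any $j$ sinks by $j$ vertex-disjoint paths.

The second concerns \textit{circulations}, that is, flows with zero net outflow at every vertex. A \textit{square} is a unit circulation around a $4$-cycle.

\begin{lemma}\label{fill}
Every integer circulation $f$ on the $d$-dimensional cube with $|f|\leq M$ is an integer combination of squares, one for each $4$-cycle, with coefficients of absolute value at most $M+d$.
\end{lemma}

\begin{proof}
We use induction on $d$; for $d=1$ we have $f=0$. Write $\partial h$ for the combination of squares with coefficient vector $h$. Let $f_0,f_1$ be the restrictions of $f$ to two opposite facets. Identifying these facets, $f_0+f_1$ is a circulation, so it equals $\partial h$ for an integer vector $h$ with $|h|\leq2M+d-1$. Write $h=h_0+h_1$ with $h_0,h_1$ integral and $|h_0-h_1|\leq1$, so that $|h_0|,|h_1|\leq M+d$.

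Subtracting $\partial h_j$ on facet $j$ leaves some $g$ on one facet and $-g$ on the other, where $2g=f_0-f_1-\partial(h_0-h_1)$. Each edge lies in fewer than $d$ four-cycles, so $|g|\leq M+d$. Remove $g$ and $-g$ using the squares between the facets. What remains is a circulation on a matching, and hence is zero.
\end{proof}

\begin{proof}[Proof of Lemma \ref{omni}]
Let $\Delta=n^{1-\kappa}$ bound the degrees of $R$, where $\kappa\leq1/2$. Choose $d$ with $2^d\leq k<2^{d+1}$. Let $K$ be the $d$-dimensional cube, with vertices representing distinct labels, together with one pendant vertex for each node $u$ of $T_a$. We denote this pendant vertex by $u$ and its neighbor by $\psi(u)$, and we attach $O(1)$ pendant vertices to each cube vertex.

We first define an abstract family $\mathcal V$ of \textit{virtual arcs} between vertices of $K$, with parallel arcs allowed. Some virtual arcs along edges of $K$ will be called \textit{tracks}. We also define \textit{blocks}, which are closed trails of at most four arcs from $\mathcal V\cup R$. The aim is that $\mathcal V\cup L$ can be partitioned into blocks for every Eulerian $L\subseteq R$.

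\step{Routes.}
For each arc $uv\in R$, choose a walk $v=z_1,z_2,\dots,z_r,z_0=u$ in $K$ of length $O(d)$ whose inner vertices lie in the cube. We can do this so that each vertex of $K$ is visited at most $M=O(\Delta d)$ times in total. Indeed, for each arc pick an independent uniformly random cube vertex, and reach it from both $\psi(v)$ and $\psi(u)$ by correcting the coordinates in order. If one such path starts at every cube vertex, then the expected number at a given vertex after $j$ coordinates is $1$. Here $O(\Delta)$ paths start at each cube vertex, so Chernoff's bound gives the assertion.

For the arc $uv$, introduce private tracks along its walk, and two private virtual arcs $z_0z_j$ and $z_jz_0$ for each $2\leq j<r$. The blocks are the triangles $z_0z_jz_{j+1}$ for $1\leq j<r$, the first of which contains $uv$, and the pairs $\{z_0z_j,z_jz_0\}$ for $2\leq j<r$. Given $L$, use the triangles if $uv\in L$, and use the pairs otherwise. This covers $L$, the tracks on the walks of arcs in $L$, and all virtual arcs so far that are not tracks.

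\step{Squares.}
For each $4$-cycle of the cube and each of its two directions, introduce $M+d$ blocks, each consisting of four private tracks. Since $L$ is Eulerian, the tracks covered so far sum to a circulation $f$ on $K$ with $|f|\leq M$. It vanishes on the pendant edges. Apply Lemma~\ref{fill} to $-f$ and use the corresponding blocks. Now, on each edge of $K$, equally many tracks are covered in the two directions.

\step{Cancellation.}
Add further tracks so that each edge $zz'$ of $K$ has exactly $m$ tracks in each direction, where $m=O(Md)$ is a power of two. Identify these with the sources (direction $zz'$) and the sinks (direction $z'z$) of a Bene\v{s} network. For each inner vertex $w$ of the network, introduce virtual arcs $w_{\rm out}$ from $z$ to $z'$ and $w_{\rm in}$ from $z'$ to $z$. Put $w_{\rm out}=w$ for sources and $w_{\rm in}=w$ for sinks. The blocks are $\{w_{\rm out},w_{\rm in}\}$ for inner vertices $w$, and $\{w_{\rm out},w'_{\rm in}\}$ for edges $ww'$ of the network.

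Given $L$, there are as many uncovered sources as uncovered sinks. Join them by disjoint paths. Use the blocks of the edges on these paths and of the inner vertices off them. This completes a partition of $\mathcal V\cup L$ into blocks.

\step{Embedding.}
The virtual arcs and the blocks do not depend on $L$. Each vertex of $K$ meets $\Delta(\log n)^{O(1)}$ virtual arcs, each arc lies in at most three blocks, and each block has at most one arc of $R$. A block passes at most once through a copy of a vertex of $G$, except that a block containing an edge of $R$ passes once through each end of that edge.

In one thin round, replace each virtual arc by a connector between the nodes represented by its ends. When building it, avoid the $O(1)$ vertices and colors already present in the blocks containing that arc. Every block then becomes a cell. In a second thin round, build an absorber for each of these cells. Let $A$ be the union of the connectors and the sets $A_C$. Given $L$, decompose $A_C\cup C$ for the cells in the partition above, and decompose $A_C$ for all other cells.
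\end{proof}

\subsection{Finding the decomposition}

The last tool is the following theorem, which we state for $4$-uniform hypergraphs and with its parameter $\delta$ equal to $\frac12$.

\begin{theorem}[Ehard, Glock and Joos, Theorem 1.2 of \cite{EGJ}]\label{nibble}
Let $\xi=1/1600$ and let $\Delta$ be sufficiently large. Let $\mathcal H$ be a $4$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1/2}$ and at most $\exp(\Delta^{\xi^2})$ edges. Suppose we are given at most $\exp(\Delta^{\xi^2})$ functions $\omega:E(\mathcal H)\to\mathbb R_{\geq0}$, each with $\omega(E(\mathcal H))\geq\Delta^{3/2}\max\omega$. Then $\mathcal H$ has a matching $\mathcal M$ with $\omega(\mathcal M)=(1\pm\Delta^{-\xi})\omega(E(\mathcal H))/\Delta$ for each of these functions.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{ext}]
The \textit{quadruple} of a triangle $(xy,i)$ is $\{xy,(x^+,i),(y^-,i),(c(xy),i)\}$. As the coloring is proper, two quadruples share at most one member.

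\step{Step 1. The reserve and its absorbers.}
Let $p=n^{-1/20000}$. Reserve each edge of $G'$ and each unclaimed pair $(c,i)$ with probability $p$. For each unclaimed pair $(v,i)$, reserve $(v^+,i)$, or $(v^-,i)$, or neither, with probabilities $p$, $p$ and $1-2p$. All choices are independent, and we claim the corresponding resources. By \ref{A1} and Chernoff's bound, we may assume that the reserved arcs form a thin set, that each quantity in the definition of sparseness grows by $O(pn)$, and that
\begin{equation}\label{reserve}
\text{every arc is in at least $p^3k/2$ quadruples whose other members are reserved.}
\end{equation}

In a thin round, build a connector from the head to the tail of each reserved arc. The reserved arcs of $T_a$ and their connectors form a thin Eulerian set $R_a$. Let $A_a$ be given by Lemma~\ref{omni}. Taking $L=\emptyset$ shows that $A_a$ is Eulerian. Call the slots in the sets $R_a\cup A_a$ \textit{flexible}. They form a thin set. For each $v$ and $i$, at most one of $(v^+,i)$ and $(v^-,i)$ is flexible, and neither is if $v\in V(P_i)$.

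\step{Step 2. Chains of toggles.}
The \textit{terminals} of a label $i$ are the vertices with a flexible slot for $i$. If there are two regions, we add the two ends of one component of $P_i$ given by \ref{A5}. Each terminal of $i$ has exactly one slot for $i$ that is not flexible.

For each label $i$ and each region, list the terminals there as $v_1,\dots,v_r$. In a thin round, build $r-1$ toggles for $i$ in this region, and let $f_j,f'_j$ be the handles of the $j$th. In one more round, use $i$-paths to join $v_j$ and those of $f'_{j-1},f_j$ that exist into a single path $S_j$. We let $S_j$ start or end at $v_j$, so that it uses the non-flexible slot of $v_j$. This last round has $O(n^{2-\kappa})$ gadgets for some $\kappa>0$, and by \ref{A1} each point is a root of $O(\beta n)$ of them. Hence the claims are sparse throughout.

Put all toggles in their first state. Let $P'_i$ consist of $P_i$ and all edges given label $i$ in this step. It is a rainbow linear forest. We regard vertices outside it as trivial components.

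\step{Step 3. A fractional decomposition.}
Let $T^*_a$ be obtained from $T_a$ by deleting $R_a$, $A_a$ and the triangles used in Step 2. It is Eulerian. Call a triangle $(e,i)$ of $T^*_a$ \textit{allowed} if $(c(e),i)$ is unclaimed and the ends of $e$ lie in different components of $P'_i$. By sparseness, each edge in $T^*_a$ is allowed with all but $O(\eta n)$ labels.

Let $B_{a,i}$ be the graph of edges allowed with $i$, on the nodes of $B_a$ whose slot for $i$ is in $T^*_a$. Its two classes have equal size. It arises from $B_a$ by deleting $O(\eta n)$ nodes and $O(\eta n)$ edges at each node, so it is $(\nu/2)$-cut-dense by $(*)$.

We claim that there are weights $w(e,i)=(1\pm O(\eta))/k$ on the allowed triangles such that every arc of $T^*_a$ has total weight exactly $1$. Start with all weights equal to $1/k$. The totals at slots are $1\pm O(\eta)$. Applying Lemma~\ref{flow}(i) in each $B_{a,i}$ makes them exactly $1$ and changes each weight by $O(\eta/n)$. The errors $g(e)=1-\sum_iw(e,i)$ at edges are then $O(\eta)$.

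Suppose now that all slots have total $1$ and $|g|\leq\rho$. Since $T^*_a$ is Eulerian, we have $\sum_{e\ni u}g(e)=0$ for each node $u$ of $B_a$, where the sum is over the edges in $T_a^*$. Add $g(e)/k$ to the weight of each allowed triangle $(e,i)$. The errors at edges become $O(\eta\rho)$. At a slot $(u,i)$, only $O(\eta n)$ terms of the zero sum are missing, so the error there is also $O(\eta\rho)$. Correct the slots by Lemma~\ref{flow}(i), changing each weight by $O(\eta\rho/n)$. The errors at edges are now $O(\eta\rho)\leq\rho/2$, and each weight has changed by $O(\rho/k)$ in all. Iterating and passing to the limit proves the claim.

\step{Step 4. An approximate decomposition without cycles.}
Let $m=\lceil n^{0.1}\rceil$. For each $i$, give each component of $P'_i$ an independent uniformly random height in $[m]$, and write $h_i(v)$ for the height of the component of $v$. For each allowed triangle $(xy,i)$, in any of the $T^*_a$, with $h_i(y)=h_i(x)+1$, put its quadruple into a hypergraph $\mathcal H$ independently with probability $kw(xy,i)/2$. Call a slot $(x^+,i)$ \textit{dead} if $h_i(x)=m$, and a slot $(y^-,i)$ dead if $h_i(y)=1$.

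Each edge in $T^*_a$ has expected degree $(1-\frac1m)\frac k{2m}$ in $\mathcal H$. Conditional on its own height, a slot in $T^*_a$ that is not dead has expected degree $\frac k{2m}$. Both degrees are sums of independent indicators. By \ref{A2}, each pair $(c,i)$ has expected degree at most $\frac k{2m}$. Its degree is a function of $O(n)$ independent choices, each of which affects it by at most $2$, since color $c$ forms a matching.

Put $\Delta=\frac k{2m}+n^{0.6}$. By the inequalities of Chernoff and McDiarmid, we may fix an outcome in which all degrees are at most $\Delta$, all arcs of the $T^*_a$ other than dead slots have degree $(1-O(n^{-0.1}))\Delta$, and each point is involved in $O(n^{0.9})$ dead slots.

For a point $z$, let $n_z=O(n)$ be the number of arcs of the $T^*_a$ involving $z$. If $n_z\geq n^{0.95}$, let $\omega_z$ count the arcs involving $z$ in a quadruple. Then $\omega_z\leq2$ and $\omega_z(E(\mathcal H))\geq(n_z-O(n^{0.9}))\Delta$. Theorem~\ref{nibble} gives a matching $\mathcal M$ such that each point is involved in at most $\lambda n$ uncovered arcs of the $T^*_a$, where $\lambda=n^{-1/2000}$. Use the triangles of $\mathcal M$. The edges that now receive label $i$ strictly increase $h_i$, so together with $P'_i$ they contain no cycle.

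\step{Step 5. Covering and absorbing the rest.}
At most $\lambda n^2$ arcs of the $T^*_a$ are uncovered. We cover them one at a time by disjoint quadruples as in \eqref{reserve}. Call a point \textit{full} if it is involved in at least $\sqrt\lambda n$ quadruples chosen in this step. There are at most $4\sqrt\lambda n$ full points. When covering an arc, we avoid all full points other than those of the arc itself. Thus each point is involved in $O(\sqrt\lambda n)$ chosen quadruples.

Each full point excludes at most one candidate for the current arc. Every member of a candidate involves a point of that arc, so members already used exclude $O(\sqrt\lambda n)$ further candidates. As $\sqrt\lambda=o(p^3)$, a candidate is always available.

The unused arcs of $R_a$ now form an Eulerian set $L_a$, since $L_a$ arises from $T_a$ by deleting $A_a$ and arc-disjoint triangles. Decompose $A_a\cup L_a$ by Lemma~\ref{omni}. We have decomposed $G$ into cycle factors $H_i\supseteq P'_i$. No pair $(c,i)$ has been used twice, because $\mathcal M$ uses distinct unclaimed pairs and every other triangle uses a pair claimed or reserved for it alone. So each $H_i$ is rainbow.

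\step{Step 6. Merging the cycles.}
By Step 4, every cycle of $H_i$ contains an edge labeled in Step 5. Such an edge uses a flexible slot, so every cycle of $H_i$ contains a terminal of $i$.

Consider the toggles one at a time. Change the state of a toggle exactly when its handles currently lie on different cycles of their factor. The factors remain edge-disjoint and rainbow, and vertices on a common cycle of a factor stay on a common cycle. Afterwards, the vertices of any two consecutive paths $S_j,S_{j+1}$ lie on one cycle. So all terminals of $i$ in a region lie on one cycle of $H_i$. If there are two regions, the chosen component of $P_i$ joins a terminal in one to a terminal in the other. Therefore each $H_i$ is a Hamilton cycle, and it contains $P_i$.
\end{proof}

\section{Concluding remarks}

For a proper coloring of a $2k$-regular graph, we have shown that the largest color bound guaranteeing a rainbow Hamilton decomposition is $(\frac12+o(1))k$ when $2k=\frac{n+1}2$, and $(1-o(1))k$ when $2k\geq(\frac12+\eps)n$. In between there is a parity obstruction. Let $q=4k-n$ be a fixed odd positive integer. Take a complete bipartite graph with classes of sizes $\frac{n\pm1}2$, add $\frac{q\pm1}2$-regular graphs inside the classes, and make $O(q^2)$ disjoint switches so that more than $qk$ edges lie inside the classes. Color these edges properly and evenly with $q+1$ colors. Every Hamilton cycle contains an odd number of them, so a rainbow one contains at most $q$, and no rainbow decomposition exists. We expect that $(\frac q{q+1}+o(1))k$ is the correct bound for every $q\geq1$.

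Our proofs use properness throughout. It would be interesting to extend Theorem~\ref{proper} to the arbitrary $\mu n$-bounded colorings of \cite{CP}, and to decide whether Theorem~\ref{strong} also holds for $D=\frac{n-1}2$, as Theorem~\ref{CKLOT} does.

\end{document}
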